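# Time-one maps of Anosov flows are $C^1$-limits of structurally stable diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every partially hyperbolic diffeomorphism with one-dimensional center and no periodic points is a $C^1$-limit of non-transitive, structurally stable diffeomorphisms. In particular, the time-one map of every Anosov flow, in every dimension, is $C^1$-approximated by Axiom A diffeomorphisms. This settles a 1974 problem of Palis and Pugh in the $C^1$ topology. It also shows that the time-one map of a geodesic flow in negative curvature is never $C^1$-robustly transitive. A local version of the theorem reduces the $C^1$ Palis density conjecture to a statement about homoclinic classes.

## 1. Introduction

Li, Shi and Xia [LSX] characterize robust transitivity for boundary-preserving partially hyperbolic diffeomorphisms with interval center leaves. Their criterion requires periodic points with center exponents of both signs. Its necessity comes from the boundary: if one sign is missing, a perturbation turns a boundary component into an attractor or a repeller.

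On a closed manifold there is no such candidate for an attractor, and the corresponding questions are old.

1. Can the time-one map of an Anosov flow be approximated by Axiom A diffeomorphisms? (Palis–Pugh [PP, Problem 20].)
2. Is the time-one map of the geodesic flow of a negatively curved surface robustly transitive? What about other transitive Anosov flows? (See [GPS], [W, Problem 1], [BG2].)
3. Can a robustly transitive diffeomorphism have no periodic points? (See [BG2], [TZ].)

### Previous results

Palis and Pugh noted that Question 1 has a positive answer for constant-time suspensions. Bonatti and Díaz [BD] showed that the time-one map of a transitive Anosov flow is a limit of robustly transitive diffeomorphisms.

Bonatti and Guelman found constraints on possible Axiom A approximations [BG1]. They also built structurally stable diffeomorphisms preserving the orbits of a transitive three-dimensional Anosov flow [BG2], without obtaining closeness to the time-one map. Following their strategy, Shi [Shi] obtained $C^1$-approximation by structurally stable maps for partially hyperbolic automorphisms of three-dimensional Heisenberg nilmanifolds.

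Recently Tsujii and Zhang [TZ] proved that, for large $r$, the time-one map of a generic volume-preserving three-dimensional Anosov flow is $C^r$-robustly transitive. In the $C^1$ topology, Crovisier and Potrie [CPo] proved a dichotomy between robust transitivity and trapping regions on an open dense set of partially hyperbolic diffeomorphisms with one-dimensional center. That dichotomy does not decide what happens near a given time-one map.

### New results

Let $M$ be a closed connected manifold of dimension $d$, and let $f\in\mathrm{Diff}^1(M)$. A compact invariant set is *partially hyperbolic with one-dimensional center* if it carries a continuous invariant splitting $E^s\oplus E^c\oplus E^u$, with $\dim E^c=1$, and there is $\lambda<1$ such that
$$\|Df^kv^s\|\le\lambda^k\min\{1,\|Df^kv^c\|\},\qquad \max\{1,\|Df^kv^c\|\}\le\lambda^k\|Df^kv^u\| \tag{1}$$
for all large $k$ and all unit vectors $v^*\in E^*$ based at a common point. The set is *neutral* if all its invariant measures have center exponent zero. Equivalently, $\frac1k\log\|Df^k|E^c\|\to0$ uniformly.

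**Theorem A.** *Let $f\in\mathrm{Diff}^1(M)$ be partially hyperbolic on $M$ with one-dimensional center, and suppose $f$ has no periodic points. Then every $C^1$-neighborhood of $f$ contains a diffeomorphism that satisfies Axiom A and strong transversality and has a nonempty proper attracting set. This diffeomorphism is structurally stable and not transitive.*

No center foliation or orientability is assumed. In particular, a $C^1$-robustly transitive partially hyperbolic diffeomorphism with one-dimensional center must have a periodic point.

**Corollary B.** *The time-one map of every Anosov flow $\varphi$ on $M$ is a $C^1$-limit of non-transitive, structurally stable Axiom A diffeomorphisms. If $\varphi$ is smooth, they can be chosen of the form $x\mapsto\varphi^{T(x)}(x)$, with $T$ smooth and $C^1$-close to $1$.*

Thus, in the $C^1$ topology, the answer to Question 1 is always yes and the answer to Question 2 is always no. By [TZ], the corollary fails in the $C^r$ topology for large $r$. The examples of [TZ] are therefore $C^r$-robustly transitive but not $C^1$-robustly transitive.

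Both results follow from a local theorem.

**Theorem C.** *Let $\Lambda_0$ be a neutral partially hyperbolic set of $f$ with one-dimensional center and no periodic points. Let $\mathcal U$ be a $C^1$-neighborhood of $f$. Then $\Lambda_0$ has an open neighborhood $O_0$ with the following property.*

*Let $\Lambda\subset O_0$ be compact and invariant, and let $O_1$ be a neighborhood of $\Lambda$. Then there is a compact neighborhood $O$ of $\Lambda$, and there are $g\in\mathcal U$, equal to $f$ outside $O_1$ and arbitrarily $C^0$-close to $f$, such that $\Lambda_g=\bigcap_{k\in\mathbb Z}g^k(O)$ is partially hyperbolic and contains disjoint, possibly empty, compact invariant sets $A,B$ satisfying:*

- *the center is uniformly contracted on $A$ and uniformly expanded on $B$;*
- *$A$ is an attracting set of $g|\Lambda_g$ with basin $\Lambda_g\setminus B$.*

*In particular, the chain recurrent set of $g|\Lambda_g$ is hyperbolic.*

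The Palis density conjecture asserts that hyperbolicity is dense away from homoclinic tangencies and heterodimensional cycles. In the $C^1$ topology, Crovisier and Pujals [CPu] proved essential hyperbolicity there. Two possible obstructions remain: non-hyperbolic homoclinic classes, and *aperiodic classes*, that is, chain recurrence classes without periodic points. We show that the second cannot occur without the first.

**Theorem D.** *Let $f$ be $C^1$-generic among the diffeomorphisms that are not approximated by homoclinic tangencies. Then every neighborhood of an aperiodic class of $f$ contains a non-hyperbolic homoclinic class. In particular, if all homoclinic classes of $f$ are hyperbolic, then $f$ satisfies Axiom A and has no cycles.*

### Idea of the proof

In small coordinates $(u,s,c)$ adapted to the splitting, consider the *lens*
$$|s|^2-1\le c\le 1-|u|^2 .$$
We push almost all of it along the center onto its *roof* $c=1-|u|^2$. This contracts the center everywhere in the lens, except in a thin layer along its *floor* $c=|s|^2-1$.

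After many iterates, a roof is flat in the $u$-direction and thin in the $s$-direction. We can therefore bend each floor slightly so that it passes between all the incoming roofs. An orbit that has once been contracted is then never expanded, and this produces the attractor.

The perturbation is $C^1$-small for two reasons. The lenses are much thinner in the center direction than in the other directions, and the push is spread along a high tower.

The attractor–repeller picture is that of [BG2, Shi]. Spreading a perturbation along a tower is classical in $C^1$ dynamics; see [BC]. The scheme is also reminiscent of Shub's $C^0$-density theorem [Shu] and of Moreira's separation of Cantor sets [M].

Sections 2–5 prove Theorem C, and Section 6 deduces the other results.

## 2. A tower and its charts

### Constants

Fix a Riemannian metric, and identify nearby tangent spaces by parallel transport. Choose a compact neighborhood $O_*$ of $\Lambda_0$ whose maximal invariant set $\Lambda_*$ is still partially hyperbolic, so that (1) holds on $\Lambda_*$ for $k\ge k_*$. Over $\Lambda_*$, let $\pi^c$ be the projection onto $E^c$ along $E^s\oplus E^u$.

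Choose $\gamma>0$ so small that $\lambda<e^{-11\gamma}$, and that $f\circ G\in\mathcal U$ whenever the diffeomorphism $G$ is sufficiently $C^0$-close to the identity and
$$\|DG-I\|\le 2(e^{10\gamma}-1)\sup\|\pi^c\|. \tag{2}$$
For an integer $n\ge k_*$, put
$$\nu=d+1,\qquad m=3\nu^2,\qquad N=mn,\qquad \varepsilon=e^{-\gamma n},\qquad \mu=\varepsilon^5 .$$
Note that $\lambda^n\le\varepsilon^{11}$. Fix $n$ so large that $\varepsilon$ is smaller than finitely many constants, depending only on $d$, that arise below, and that on $\Lambda_0$
$$e^{-\gamma k/m}<\|Df^k|E^c\|<e^{\gamma k/m}\qquad(n\le k\le N). \tag{3}$$

### The tower

We use Gutman's marker theorem [G, Theorem 6.1], in the form stated in [Sz, §2]:

> For a homeomorphism without periodic points of a compact metric space of dimension at most $d$, and any $n'\ge1$, there is an open set $Z'$ such that the first $n'$ iterates of $\overline{Z'}$ are pairwise disjoint and the first $2(d+1)n'$ iterates of $Z'$ cover the space.

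**Lemma 1.** *There is a compact set $Z\subset\Lambda_0$ such that the sets $f^k(Z)$, $0\le k<n$, are pairwise disjoint, any $N$ consecutive points of an orbit in $\Lambda_0$ include a point of $Z$, and $E^c|Z$ is orientable.*

*Proof.* Apply the marker theorem to $\Lambda_0$ with $n'=\nu n$. Using a fine triangulation, cover $M$ by compact sets $F_0,\dots,F_d$, each a finite disjoint union of compact sets of small diameter. Then $E^c$ is orientable over each $\Lambda_0\cap F_l$. Put
$$Z=\bigcup_{l=0}^d f^{ln}(\overline{Z'}\cap F_l).$$
The first $n$ iterates of these $d+1$ pieces are all disjoint, and $E^c$ is orientable over each piece. Any $2\nu n'+dn\le N$ consecutive points of an orbit include a point of $Z$. ∎

Choose open sets $W_0,W\subset M$ with $Z\subset W_0\subset\overline{W_0}\subset W$. Take them so small that the sets $f^k(\overline W)$, $0\le k<n$, are pairwise disjoint and $E^c$ has a continuous unit section $X_0$ over $\Lambda_*\cap\overline W$. Extend $X_0$ to a continuous vector field on $M$.

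Choose the neighborhood $O_0\subset O_*$ so small that (3) holds on $\Lambda_*\cap O_0$ and
$$\overline{O_0}\subset\bigcup_{0\le k<N}f^{-k}(W_0). \tag{4}$$

Now let $\Lambda$ and $O_1$ be as in Theorem C. Three parameters remain, and they are chosen **in this order**: a large $K$, a small $\sigma$, and a small $\rho$. We use two conventions.

- $C_n$ denotes constants that may depend on the choices already made, but not on $K,\sigma,\rho$.
- $o(1)$ denotes quantities that, for fixed $K$, can be made uniformly as small as we wish by taking $\sigma$ small and then $\rho$ small.

Let $O\subset O_0$ be the closed $\sigma$-neighborhood of $\Lambda$, and put
$$\Gamma=O\cap\overline{W_0},\qquad \delta=\rho/K.$$
Let $X$ be a smooth vector field with $\|X-X_0\|\le\sigma$, chosen independently of $\rho$, and let $\Phi$ be its flow.

### Charts

For $p\in O$ choose $\bar p\in\Lambda$ within distance $\sigma$ of $p$. For $p\in\Gamma$ define
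$$\psi_p(u,s,c)=\Phi^{\delta c}\big(\exp_p\rho(u+s)\big),\qquad (u,s,c)\in E^u_{\bar p}\times E^s_{\bar p}\times\mathbb R .$$
Write $\Delta_R=\{|u|,|s|,|c|\le R\}$. For any fixed $R$ and small $\sigma,\rho$, the map $\psi_p$ embeds $\Delta_R$ in $W$. In every chart, $\Phi^{\delta t}$ is exactly the translation $c\mapsto c+t$.

On $E^s_{\bar q}$ define the norms $|s|_k=\|Df^{-k}(\bar q)s\|$ for $0\le k\le N$. Then
$$|s|_k\le C_n|s|,\qquad |s|_k\le\lambda^n|s|_{k'}\quad\text{if }k'\ge k+n. \tag{5}$$

**Lemma 2.** *Fix $R$. Let $p,q\in\Gamma$, and let $k=0$ or $n\le k\le N$. Suppose $f^k\psi_p(\Delta_R)$ meets $\psi_q(\Delta_R)$. Then there is an affine map*
$$(u,s,c)\mapsto z_0+(L^uu,L^ss,L^cc)$$
*such that, on $\Delta_R$, the map $\psi_q^{-1}f^k\psi_p$ and its inverse are $o(1)$-close in $C^1$ to this affine map and its inverse. Moreover:*

(a) *if $k=0$, then $L^u,L^s$ are isometries and $L^c=1$;*

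(b) *if $k\ge n$, then $\|(L^u)^{-1}\|\le\lambda^n$, $\ |L^ss|_k=|s|$, and $\varepsilon\le|L^c|\le\varepsilon^{-1}$.*

*Proof.* On any fixed box, $\rho^{-1}D\psi_p$ is $o(1)$-close to the linear map
$$S_p(u,s,c)=u+s+cX_0(\bar p)/K .$$
The point $y=f^{-k}(\bar q)$ is $o(1)$-close to $\bar p$. Since $K$ is fixed and $Df^k$ is uniformly continuous, the derivative of $\psi_q^{-1}f^k\psi_p$ is $o(1)$-close to $S_q^{-1}Df^k(y)S_p$.

By continuity of the splitting, we may replace parallel transport on each $E^*_{\bar p}$ by an isometry $E^*_{\bar p}\to E^*_y$, at the cost of a further $o(1)$. The resulting linear map is block diagonal. Statement (a) follows from the continuity of $X_0$, and (b) follows from (1) and (3). The inverse is treated in the same way. ∎

## 3. Roofs and floors

Choose a maximal set $P\subset\Gamma$ such that the sets $\psi_p(\Delta_{1/10})$, $p\in P$, are pairwise disjoint. The set $P$ is finite. Maximality and Lemma 2(a) give
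$$\Gamma\subset\bigcup_{p\in P}\psi_p(\Delta_{1/4}). \tag{6}$$
Lemma 2(a) and a comparison of volumes also give a *packing bound*: for fixed $R$, each $\psi_p(\Delta_R)$ meets at most $C(R,d)$ of the sets $\psi_{p'}(\Delta_R)$, $p'\in P$.

Given numbers $r_p\in[0,\frac12]$, define the *roofs*
$$a_p(u)=1+r_p-|u|^2,\qquad T_p=\psi_p\{(u,s,a_p(u)):|u|,|s|\le2\}\subset\psi_p(\Delta_3).$$
We first put the roofs in general position, with a bound independent of $n$.

**Lemma 3.** *There are $\kappa\in(0,1)$, depending only on $d$, and a choice of the $r_p$ for which the following configuration does not occur: distinct $p_1,\dots,p_\nu\in P$ and points $\psi_{p_1}(u_i,s_i,c_i)\in T_{p_i}$ with*
$$|u_i-u_1|\le\kappa,\qquad |s_i-s_1|\le14\nu+1,\qquad |c_i-c_1|\le\kappa\qquad(1\le i\le\nu).$$

*Proof.* Choose the $r_p$ independently and uniformly in $[0,\frac12]$. All implied constants in this proof depend only on $d$.

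The configuration can occur only for tuples such that each $\psi_{p_i}(\Delta_3)$ meets $\psi_{p_1}(\Delta_{14\nu+4})$. By the packing bound, each $p$ belongs to $O(1)$ such tuples.

Fix one of them. By Lemma 2(a), there are $u_i^0,c_i^0$, independent of the random choices, such that in the chart $\psi_{p_1}$ the points of $T_{p_i}$ satisfy
$$|u-u_i^0|\le3,\qquad c=c_i^0+r_{p_i}-|u-u_i^0|^2+o(1).$$
Since $\dim E^u\le d-1$, the ball $|u|\le2$ has a $\kappa$-net with $O(\kappa^{1-d})$ points. If the configuration occurs, then for some $u$ in this net the $\nu$ numbers
$$c_i^0+r_{p_i}-|u-u_i^0|^2$$
lie within $O(\kappa)$ of each other. This event has probability $O(\kappa^{1-d}\kappa^{\nu-1})=O(\kappa)$, and it depends only on $r_{p_1},\dots,r_{p_\nu}$.

The Lovász local lemma [AS, Chapter 5] says that finitely many events can be avoided simultaneously if each is independent of the family of all but at most $j$ of the others and has probability at most $1/(e(j+1))$. Here $j=O(1)$, so the lemma applies for small $\kappa$. ∎

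Fix these roofs. The next lemma is the main step: it threads each floor between all the incoming roofs.

**Lemma 4.** *For each $q\in P$ there is a smooth function $b_q$ on $\{s\in E^s_{\bar q}:|s|\le3\}$ with*
$$\big|b_q(s)-(|s|^2-1)\big|\le\tfrac1{10},\qquad \|Db_q\|\le C_n,$$
*and with the following property. If $(u,s,c)\in\Delta_3$ and $\psi_q(u,s,c)\in f^k(T_p)$ for some $p\in P$ and $n\le k\le N$, then*
$$|c-b_q(s)|\ge\varepsilon^3 .$$

*Proof.* Call a pair $i=(p,k)$, with $n\le k\le N$, a *tile of age $k$* if $f^k(T_p)$ meets $\psi_q(\Delta_3)$. Mark a point $\psi_q(u_i,s_i,c_i)$ in this intersection. We need three facts about tiles.

*The ages are well separated.* If the age $k$ occurs, then $f^{-k}(q)$ is close to $\overline{W_0}$ and so lies in $W$. Distinct ages therefore differ by at least $n$. List them as $k_1<k_2<\cdots$, and put $k_0=0$. There are at most $m$ ages.

*Tiles are thin and flat.* Every point $\psi_q(u,s,c)$ of $f^k(T_p)\cap\psi_q(\Delta_3)$ satisfies
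$$|s-s_i|_k\le5,\qquad |c-c_i|\le25\lambda^n/\varepsilon. \tag{7}$$
To see this, pull this point and the marked point back to $T_p$. In the chart $\psi_p$, their $s$-coordinates differ by at most $4$. By Lemma 2(b), their $u$-coordinates differ by at most $6\lambda^n+o(1)$. Since $a_p$ is $4$-Lipschitz on $|u|\le2$, their $c$-coordinates differ by at most $24\lambda^n+o(1)$. Pushing forward gives (7).

*Tiles of one age are sparse.* There are no $\nu$ distinct tiles of the same age $k$ that pairwise satisfy
$$|s_i-s_{i'}|_k\le14\nu,\qquad |c_i-c_{i'}|\le\kappa\varepsilon/2. \tag{8}$$
Otherwise, pull their marked points back to the chart of the first tile. By Lemma 2(b), their three coordinates differ by at most $6\lambda^n+o(1)$, $14\nu+o(1)$ and $\kappa/2+o(1)$. This contradicts Lemma 3.

We now treat the ages in increasing order. Put $\eta_l=\varepsilon^2(16\nu)^{-l}$ and $b^0(s)=|s|^2-1$. We construct smooth functions $b^l$ on $\{|s|\le3\}$ such that:

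1. $b^l$ is $6$-Lipschitz for $|\cdot|_{k_l}$;
2. $|b^l-b^{l-1}|\le\eta_{l-1}$;
3. $|b^l(s)-c_i|\ge4\eta_l$ whenever $i$ has age $k_l$ and $|s-s_i|_{k_l}\le5$.

The function $b^0$ has property 1. Suppose $b^{l-1}$ is given. Write $\eta=\eta_{l-1}$, and measure distances with $|\cdot|_{k_l}$. By (5), $b^{l-1}$ is $6\lambda^n$-Lipschitz in this norm.

For a tile $i$ of age $k_l$, let $e_i=c_i-b^{l-1}(s_i)$. Call $i$ *dangerous* if $|e_i|\le2\eta$. Join two dangerous tiles when their points $s_i$ are within distance $14$, and call the connected components *clusters*.

Each cluster has fewer than $\nu$ tiles. Indeed, a connected set of $\nu$ dangerous tiles would satisfy (8), because $4\eta+84\nu\lambda^n\le\kappa\varepsilon/2$.

Hence, for each cluster, one of the $\nu$ numbers $\eta/\nu,2\eta/\nu,\dots,\eta$ is at distance at least $\eta/(2\nu)$ from all the $e_i$ of the cluster. Call this number $t$. Choose a smooth $1$-Lipschitz function $\chi$, with values in $[0,1]$, that equals $1$ within distance $5$ of the points $s_i$ of the cluster and is supported within distance $7$ of them. Different clusters give disjoint supports. Set
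$$b^l=b^{l-1}+\sum_{\text{clusters}}t\chi .$$
Properties 1 and 2 are clear. Suppose $s$ is within distance $5$ of $s_i$. If $i$ is dangerous, then $|b^l(s)-c_i|\ge\eta/(2\nu)-30\lambda^n$. If it is not, then $|b^l(s)-c_i|\ge\eta-30\lambda^n$. Both bounds exceed $\eta/(4\nu)=4\eta_l$, since $\lambda^n\le\varepsilon^{11}$ and $l\le m$. This proves property 3.

Let $b_q$ be the last function constructed. Then $|b_q-b^l|\le2\eta_l$ for every $l$. In particular $|b_q-b^0|\le\frac1{10}$. Property 1 and (5) give $\|Db_q\|\le C_n$. Finally, at a point of a tile of age $k_l$, property 3 and (7) give
$$|c-b_q(s)|\ge2\eta_l-25\lambda^n/\varepsilon\ge\eta_m\ge\varepsilon^3.\qquad∎$$

## 4. The perturbation

### Pushing to the roofs

For $p\in P$ and $x=\psi_p(u,s,c)\in\psi_p(\Delta_2)$, put
$$\alpha_p(x)=a_p(u)-c,\qquad \beta_p(x)=c-b_p(s).$$
Let $\partial$ denote differentiation along $\delta X$. Then $\partial\alpha_p=-1$ and $\partial\beta_p=1$. Also $|\alpha_p|\le5$ and
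$$\alpha_p+\beta_p\le2.6-|u|^2-|s|^2.$$
If $\alpha_p$ and $\beta_p$ are both at least $-\frac14$, it follows that $x\in\psi_p(\Delta_{1.8})$.

Overlapping lenses are combined by taking the largest push, and we smooth the result by averaging. Let $\xi_0,\xi_p,\xi_p'$ be independent random variables with a smooth even density supported in $[-\mu,\mu]$. Define
$$\tau(x)=\mathbb E\,\max\Big\{\xi_0,\ \max_{p:\,x\in\psi_p(\Delta_2)}\min\big\{(1-\mu)\alpha_p(x)+\xi_p,\ (\mu^{-1}-1)\beta_p(x)+\xi_p'\big\}\Big\}.$$
The term indexed by $p$ plays no role outside $\psi_p(\Delta_{1.8})$. So $\tau$ is locally a mollified piecewise linear function of smooth functions, and it is smooth on $M$. It is supported in the compact set $\bigcup_p\psi_p(\Delta_2)\subset W$, and $0\le\tau\le3$.

Almost surely, the expression under the expectation equals exactly one of its entries. Let $v_p(x)$ be the probability that this is the entry containing $\alpha_p$, and $w_p(x)$ the probability that it is the entry containing $\beta_p$. These are smooth functions, and
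$$d\tau=\sum_p\big[(1-\mu)v_p\,d\alpha_p+(\mu^{-1}-1)w_p\,d\beta_p\big].$$
Put $v=\sum v_p$ and $w=\sum w_p$. Both vanish outside $W$, and $v+w\le1$. We obtain
$$J:=1+\partial\tau=(1-v-w)+\mu v+\mu^{-1}w\in[\mu,\mu^{-1}]. \tag{9}$$
Lemmas 2(a) and 4 also give
$$\|D(\tau\circ\psi_p)\|\le C_n\quad\text{on }\Delta_5. \tag{10}$$

For $\theta\in[0,1]$ define
$$h_\theta(x)=\Phi^{\delta\theta\tau(x)}(x),\qquad h=h_1 .$$
Along each orbit of $\Phi$, the map $h_\theta$ has bounded displacement and derivative $1-\theta+\theta J>0$. It is therefore a diffeomorphism of $M$, supported in $\bigcup_p\psi_p(\Delta_2)$.

**Lemma 5.**

(i) *If $v(x)>0$, then $h(x)=\Phi^{\delta t}(y)$ for some $y$ in a roof $T_p$ and some $|t|\le8\mu$.*

(ii) *If $w(x)>0$, then $x\in\psi_q(\Delta_2)$ and $|\beta_q(x)|\le4\mu$ for some $q\in P$.*

(iii) *If $v(x)=w(x)=0$, then $h(x)=x$.*

(iv) *If $x\in\Gamma$, then $v(x)+w(x)=1$.*

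*Proof.* The random terms change each entry, and hence the whole expression, by at most $\mu$. So if an entry is selected with positive probability, its deterministic part is within $3\mu$ of $\tau(x)$.

If $v_p(x)>0$, this gives $|\tau(x)-\alpha_p(x)|\le8\mu$. Since $\Phi^{\delta\alpha_p(x)}(x)\in T_p$, (i) follows. If $w_q(x)>0$, it gives $(\mu^{-1}-1)|\beta_q(x)|\le3+3\mu$, and (ii) follows. In case (iii), $\tau(x)=\mathbb E\xi_0=0$. In case (iv), (6) provides $p$ with $\alpha_p(x),\beta_p(x)>\frac12$, so $\xi_0$ is never selected. ∎

### Spreading the push along the tower

For $J\in[\mu,\mu^{-1}]$ we have
$$\Big|\frac{d}{d\theta}\log(1-\theta+\theta J)\Big|\le\frac{1-\mu}{1-\theta+\theta\mu}+\frac{\mu^{-1}-1}{1-\theta+\theta\mu^{-1}} .$$
The right side has integral $2\log(1/\mu)=10\gamma n$ over $[0,1]$. Choose $0=\theta_0<\dots<\theta_n=1$ dividing this integral into $n$ equal parts. Define
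$$H_k=h_{\theta_{k+1}}\circ h_{\theta_k}^{-1},\qquad
G=\begin{cases}f^kH_kf^{-k}&\text{on }f^k(W),\ 0\le k<n,\\ \mathrm{id}&\text{elsewhere,}\end{cases}
\qquad g=f\circ G .$$
By induction, $g^k=f^k\circ h_{\theta_k}$ on $W$ for $0\le k\le n$. In particular,
$$g^k(W)=f^k(W)\quad(0\le k\le n),\qquad g^n=f^n\circ h\ \text{ on }W. \tag{11}$$

By (10) and the choice of the $\theta_k$, the derivative of $H_k$ at a point of $\psi_p(\Delta_2)$, read in that chart, has the form
$$(\dot u,\dot s,\dot c)\mapsto(\dot u,\dot s,\zeta\dot c+\ell(\dot u,\dot s)),\qquad e^{-10\gamma}\le\zeta\le e^{10\gamma},\quad\|\ell\|\le C_n .$$
Up to $o(1)$, returning to $M$ amounts to conjugating by $S_p$, which divides $\ell$ by $K$. Conjugating further by $Df^k$ carries $\pi^c$ to $\pi^c$ and multiplies the errors by at most $C_n$. Hence, on the support of $G$,
$$\big\|DG-\big(I+(\zeta-1)\pi^c\big)\big\|\le C_n/K+o(1), \tag{12}$$
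where $\pi^c$ is taken at a nearby point of $\Lambda$.

Thus (2) holds for large $K$ and small $\sigma,\rho$. The support of $G$ is $o(1)$-close to $\Lambda$, so it lies in $O_1$. As $\rho\to0$, the set $O$ stays fixed and $G\to\mathrm{id}$ in $C^0$. Therefore $g\in\mathcal U$, $g=f$ outside $O_1$, and $g$ is as $C^0$-close to $f$ as we wish.

## 5. The dynamics of $g$

Consider an orbit in $\Lambda_g$, and call its points in $W$ *visits*. For small $\rho$, (4) also holds with $g$ in place of $f$. Hence
$$\text{any }N\text{ consecutive points of the orbit include a point of }\Gamma. \tag{13}$$
By (11), if $x$ and $g^k(x)$ are consecutive visits, then $n\le k\le N$ and $g^k=f^k\circ h$ near $x$.

**Lemma 6.** *If $x\in\Lambda_g$ and $v(x)>0$, then $w(g^kx)=0$ for all $k\ge1$.*

*Proof.* Take a counterexample $(x,k)$ with $k$ minimal, and put $x'=g^k(x)$. Both $x$ and $x'$ are visits, so $k\ge n$.

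By minimality, $v=w=0$ at all intermediate points. By Lemma 5(iv), none of them lies in $\Gamma$, so $k\le N$ by (13). By Lemma 5(iii), $h$ fixes all of them, so $x'=f^k(h(x))$.

By Lemma 5(i), $h(x)=\Phi^{\delta t}(y)$ with $y\in T_p$ and $|t|\le8\mu$. By Lemma 5(ii), $x'\in\psi_q(\Delta_2)$ with $|\beta_q(x')|\le4\mu$. By Lemma 2(b), the coordinates $(u,s,c)$ of $f^k(y)$ in the chart $\psi_q$ differ from those of $x'$ by at most $o(1)$, $o(1)$ and $8\mu/\varepsilon+o(1)$. So $(u,s,c)\in\Delta_3$ and
$$|c-b_q(s)|\le4\varepsilon^5+8\varepsilon^4+o(1)<\varepsilon^3 .$$
This contradicts Lemma 4. ∎

Define the compact invariant sets
$$A=\{x\in\Lambda_g:w(g^kx)=0\ \ \forall k\in\mathbb Z\},\qquad B=\{x\in\Lambda_g:v(g^kx)=0\ \ \forall k\in\mathbb Z\}.$$
They are disjoint by (13) and Lemma 5(iv).

**The set $A$ is attracting.** Let
$$U=\{x\in\Lambda_g: v(g^{-k}x)>0\text{ for some }0\le k<N\}.$$
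This set is open in $\Lambda_g$, and it contains $A$ by (13) and Lemma 5(iv). By Lemma 6 and continuity, $w\circ g^k=0$ on $\overline U$ for every $k\ge1$. Using (13) and Lemma 5(iv) again, we get
$$g^k(\overline U)\subset U\quad(k\ge N),\qquad \bigcap_{k\ge0}g^k(\overline U)=A .$$
An orbit meets $U$ exactly when it is not contained in $B$. So $A$ is an attracting set of $g|\Lambda_g$ with basin $\Lambda_g\setminus B$. Consequently the chain recurrent set of $g|\Lambda_g$ lies in $A\cup B$.

**The sets $A$ and $B$ are hyperbolic.** By (12), at every $x\in O$ the map $Dg(x)$ is within $C_n/K+o(1)$ of $Df(\bar x)(I+(\zeta-1)\pi^c)$, for some $\zeta\in[e^{-10\gamma},e^{10\gamma}]$. These linear maps preserve the splitting of $f$, and they keep it dominated because $\lambda e^{10\gamma}<1$.

The cone criterion therefore applies with cones of any prescribed small width, once $K$ is large and $\sigma,\rho$ are small. So $\Lambda_g$ has a partially hyperbolic splitting $E^s_g\oplus E^c_g\oplus E^u_g$, which we may take as close as we wish to that of $f$, with $n$ fixed.

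As in (12), $Dh$ is within $C_n/K+o(1)$ of $I+(J-1)\pi^c$. Together with (3), this gives, for consecutive visits $x$ and $g^k(x)$,
$$\tfrac12e^{-\gamma k/m}J(x)\le\|Dg^k|E^c_g(x)\|\le2e^{\gamma k/m}J(x). \tag{14}$$

By (9) and Lemma 5(iv), we have $J\le1$ on $A$ and $J=\mu$ on $A\cap\Gamma$. A first return to $\Gamma$ takes at most $N$ iterates and consists of at most $m$ passages between consecutive visits. On $A$, its center derivative is therefore at most
$$2^me^{\gamma N/m}\mu=2^m\varepsilon^4\le\tfrac12 .$$
Likewise $J\ge1$ on $B$ and $J=\mu^{-1}$ on $B\cap\Gamma$. On $B$, the center derivative of a first return is at least $2^{-m}\varepsilon^{-4}\ge2$.

So the center is uniformly contracted on $A$ and uniformly expanded on $B$. This proves Theorem C. ∎

## 6. Consequences

### Proof of Theorem A

An ergodic measure with nonzero center exponent would be hyperbolic, with a dominated splitting into stable and unstable spaces. For a $C^1$ diffeomorphism, such a measure is supported on the homoclinic class of a hyperbolic periodic point [C, Proposition 1.4]. Since $f$ has no periodic points, $M$ is neutral.

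Apply the construction with $\Lambda_0=\Lambda=M$, so that $\Lambda_g=M$. We first check that $A$ and $B$ are nonempty. For small $\rho$, the set $\Gamma=\overline{W_0}$ contains a $\Phi$-orbit segment of duration $10\delta$. On this segment,
$$v+w=1,\qquad \partial\tau=(\mu-1)v+(\mu^{-1}-1)w .$$
Since $0\le\tau\le3$, neither $v$ nor $w$ vanishes identically there. By Lemma 6, the forward orbit of a point with $v>0$ accumulates in $A$, and the backward orbit of a point with $w>0$ accumulates in $B$. Thus $A$ is a nonempty proper attracting set, and $g$ is not transitive.

The chain recurrent set of $g$ is hyperbolic, so $g$ satisfies Axiom A. At every point $x$, the stable manifold has tangent space containing $E^s_g$, and the unstable manifold has tangent space containing $E^u_g$. If $x\notin B$, its forward orbit converges to $A$, so $E^c_g(x)$ is tangent to the stable manifold. If $x\in B$, then $E^c_g(x)$ is tangent to the unstable manifold. This proves strong transversality.

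By Robinson's theorem [R], Axiom A and strong transversality imply $C^1$ structural stability. ∎

### Proof of Corollary B

An Anosov flow has countably many closed orbits. Choose $t$ close to $1$ that is not a rational multiple of any period. Then $f=\varphi^t$ is $C^1$-close to $\varphi^1$, is partially hyperbolic with one-dimensional center, and has no periodic points. Theorem A applies.

If $\varphi$ is smooth, choose a metric in which its generator has unit length, and take this generator for both $X_0$ and $X$. Since $f$ commutes with $\Phi=\varphi$, the construction gives $g(x)=\varphi^{T(x)}(x)$, with $T$ smooth and $|T-t|\le3\delta$. The formula $Dg=D\varphi^{T}+X\otimes dT$ then shows that $dT$ is small. ∎

*Remark.* The same argument applies to every diffeomorphism of a principal circle bundle that commutes with the circle action and covers an Anosov diffeomorphism. Composing with a suitable small rotation removes all periodic points, and Theorem A applies.

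### Proof of Theorem D

We use two generic properties.

- Every chain recurrence class containing a periodic point is a homoclinic class [BC].
- Away from homoclinic tangencies, every aperiodic class is partially hyperbolic with one-dimensional center and is neutral [CSY].

We also use standard facts about the chain recurrent set $CR$. It is upper semicontinuous in the $C^0$ topology, and the restriction of a map to it is chain recurrent. Its classes form a compact totally disconnected space. A hyperbolic class is open in $CR$ and contains a periodic point.

For each $V$ in a countable base of $M$, let $\mathcal H_V$ be the $C^1$-interior of the set of diffeomorphisms with no aperiodic class meeting $V$. Each $\partial\mathcal H_V$ is closed and nowhere dense. Let $f$ have the two generic properties and lie in no $\partial\mathcal H_V$.

Suppose that some neighborhood of an aperiodic class $\mathcal C$ contains no non-hyperbolic homoclinic class. Inside it, choose a union of classes $Y\supset\mathcal C$ that is open and closed in $CR(f)$, and so close to $\mathcal C$ that it is partially hyperbolic with one-dimensional center. Choose $V$ meeting $\mathcal C$ with $\overline V\cap CR(f)\subset Y$.

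Every class in $Y$ is hyperbolic or aperiodic. So the union $\Lambda_0$ of the aperiodic classes in $Y$ is compact. Each ergodic measure on $\Lambda_0$ has a zero exponent, which must be its center exponent. Hence $\Lambda_0$ is neutral.

Given a neighborhood $\mathcal U$ of $f$, take $O_0$ from Theorem C. By compactness, only finitely many classes meet $Y\setminus O_0$, and they are hyperbolic. Let $\Sigma$ be their union. Apply Theorem C to $\Lambda=Y\setminus\Sigma$, with $\overline{O_1}$ disjoint from $\Sigma$.

If the resulting $g$ is sufficiently $C^0$-close to $f$, then $CR(g)$ splits into three compact invariant parts, lying near $\Lambda$, $\Sigma$ and $CR(f)\setminus Y$. The first lies in the chain recurrent set of $g|\Lambda_g$, so it is hyperbolic. The second is hyperbolic because $g=f$ near $\Sigma$. The third misses $\overline V$.

These three properties persist under $C^1$-small perturbations of $g$, so $g\in\mathcal H_V$. As $\mathcal U$ was arbitrary, $f\in\overline{\mathcal H_V}$, and therefore $f\in\mathcal H_V$. This contradicts $\mathcal C\cap V\ne\emptyset$.

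Finally, if all homoclinic classes of $f$ are hyperbolic, it follows that there are no aperiodic classes. Then $CR(f)$ is a finite union of hyperbolic classes, so $f$ satisfies Axiom A and has no cycles. ∎

## References

[AS] N. Alon, J. Spencer, *The Probabilistic Method*, Wiley.

[BC] C. Bonatti, S. Crovisier, Récurrence et généricité, *Invent. Math.* 158 (2004).

[BD] C. Bonatti, L. J. Díaz, Persistent nonhyperbolic transitive diffeomorphisms, *Ann. of Math.* 143 (1996).

[BG1] C. Bonatti, N. Guelman, Transitive Anosov flows and Axiom-A diffeomorphisms, *Ergodic Theory Dynam. Systems* 29 (2009).

[BG2] C. Bonatti, N. Guelman, Axiom A diffeomorphisms derived from Anosov flows, *J. Mod. Dyn.* 4 (2010).

[C] S. Crovisier, Partial hyperbolicity far from homoclinic bifurcations, *Adv. Math.* 226 (2011).

[CPo] S. Crovisier, R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms, arXiv:2607.04496.

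[CPu] S. Crovisier, E. Pujals, Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms, *Invent. Math.* 201 (2015).

[CSY] S. Crovisier, M. Sambarino, D. Yang, Partial hyperbolicity and homoclinic tangencies, *J. Eur. Math. Soc.* 17 (2015).

[G] Y. Gutman, Mean dimension and Jaworski-type theorems, *Proc. London Math. Soc.* 111 (2015).

[GPS] M. Grayson, C. Pugh, M. Shub, Stably ergodic diffeomorphisms, *Ann. of Math.* 140 (1994).

[LSX] W. Li, Y. Shi, M. Xia, Robust transitivity of partially hyperbolic diffeomorphisms with interval central leaves, arXiv preprint (2025).

[M] C. G. Moreira, There are no $C^1$-stable intersections of regular Cantor sets, *Acta Math.* 206 (2011).

[PP] J. Palis, C. Pugh, Fifty problems in dynamical systems, in *Dynamical Systems—Warwick 1974*, Lecture Notes in Math. 468.

[R] C. Robinson, Structural stability of $C^1$ diffeomorphisms, *J. Differential Equations* 22 (1976).

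[Shi] Y. Shi, Partially hyperbolic diffeomorphisms on Heisenberg nilmanifolds and holonomy maps, *C. R. Math.* 352 (2014).

[Shu] M. Shub, Structurally stable diffeomorphisms are dense, *Bull. Amer. Math. Soc.* 78 (1972).

[Sz] G. Szabó, The Rokhlin dimension of topological $\mathbb Z^m$-actions, *Proc. London Math. Soc.* 110 (2015); arXiv:1308.5418.

[TZ] M. Tsujii, Z. Zhang, Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow, arXiv:2604.18891.

[W] A. Wilkinson, Conservative partially hyperbolic dynamics, *Proceedings of the ICM* (2010).
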